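\documentclass[12pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\def\P{{\mathbb P}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\bu{{\mathbf u}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Box Crossings and Discontinuity of the Crossing Probability
in Fractal Percolation\\ in Three and More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We consider Mandelbrot's fractal percolation in $[0,1]^d$ with subdivision
parameter $N$. For $d=3$ and every $N\geq2$, and for every $d$ when $N$ is
odd, we prove that the cube is crossed with positive probability as soon as
the limit set can have a connected component larger than one point. Hence the
crossing threshold equals the threshold for total disconnectedness, and the
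crossing probability jumps there. Both statements were conjectured for all
$N$, and for $d\geq3$ Broman and Camia had proved them for large $N$.

For the vacant set of the scale invariant Boolean model we prove a
Russo-Seymour-Welsh theorem in every dimension: at the critical intensity,
every box, however long and thin, is crossed lengthwise with positive
probability.

These results come from a general theorem on self-similar random closed sets,
which assumes neither positive association nor reflection symmetry. Unless
such a set is totally disconnected, there is an affine subspace of dimension
at least two in which it follows every path at large scales. The proof uses
the entropy theory of a stationary process obtained by zooming in on a
connected component.
\end{abstract}

\section{Introduction and First Results}

Mandelbrot's fractal percolation~\cite{Mandelbrot} depends on two integers
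$d,N\geq2$ and a number $p\in[0,1]$. The cube $[0,1]^d$ is cut into $N^d$
congruent closed cubes, each of which is kept with probability $p$,
independently of the others. Every cube that is kept is treated in the same
way, and so on. The union of the cubes kept at step $k$ decreases, as
$k\to\infty$, to a compact set $C_N$.

We say that a set \emph{crosses} a box $[a_1,b_1]\times\dots\times[a_d,b_d]$
if it has a connected subset which lies in the box and meets both of the faces
$x_1=a_1$ and $x_1=b_1$. Let $\theta_{N,d}(p)$ be the probability that $C_N$
crosses $[0,1]^d$. There are two natural thresholds for connectivity,
\begin{align*}
p_c(N,d)&:=\inf\{p:\theta_{N,d}(p)>0\},\\
\hat p_c(N,d)&:=\inf\{p:\P_p(C_N\text{ is not totally disconnected})>0\}.
\end{align*}
Clearly $\hat p_c\leq p_c$, and it is known that $0<\hat p_c<1$
\cite{CCD,BC10}.

In the plane, the work of Chayes, Chayes and Durrett~\cite{CCD} and of Dekking
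and Meester~\cite{DM} shows that the two thresholds agree and that
$\theta_{N,2}(p_c)>0$. Thus the model passes from dust to crossings in a
single jump. Chayes, Chayes, Grannan and Swindle~\cite{CCGS} took up the case
$d=3$, and obtained a jump for the probability of crossing the flat box
$[0,1]\times[0,2]^2$. For the cube itself, Broman and Camia~\cite{BC08} proved
that $\theta_{N,d}(p_c)>0$ when $N\geq N_0(d)$, using the large-$N$ comparison
with site percolation from~\cite{ChCh,FG}. In~\cite{BC10} they showed that
nontrivial components exist at $\hat p_c$ for all $N$ and $d$, and that
$\hat p_c=p_c$ when $N$ is large. That paper states the conjectures that
$\theta_{N,d}(p_c)>0$ and $\hat p_c=p_c$ for all $N$. The recent
survey~\cite{KT} reports the same state of affairs.

The difficulty is to turn a connection of unknown shape into one of prescribed
shape. In the plane this is done by Russo-Seymour-Welsh (RSW) arguments, which
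rest on the fact that transversal crossings intersect. On a lattice of higher
dimension, two clusters that come close can be joined by opening a few sites.
Neither device is available here. Connected sets in $\R^3$ can pass each
other, and reinstating finitely many cubes need not join them, because the
reinstated cubes have holes at all smaller scales. We will instead join two
connected sets at a point near which they have exactly the same fine
structure.

\begin{theorem}\label{thm-cube}
Suppose that $d=3$ and $N\geq2$, or that $d\geq3$ and $N$ is odd. Then
\[
\theta_{N,d}(\hat p_c(N,d))>0.
\]
\end{theorem}

Since $\theta_{N,d}$ vanishes below $\hat p_c$, both conjectures follow in
these cases.

\begin{corollary}
For $d$ and $N$ as in Theorem~\ref{thm-cube}, $p_c(N,d)=\hat p_c(N,d)$, and
$\theta_{N,d}$ is discontinuous at this point.
\end{corollary}

To speak of other boxes, we place independent copies of $C_N$ in the cubes
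$z+[0,1]^d$, $z\in\Z^d$, and call their union $C$. For $p<\hat p_c$ this set is
almost surely totally disconnected~\cite[Corollary~4.2]{BC10}.

\begin{theorem}\label{thm-boxes}
Let $N\geq2$ and $p=\hat p_c(N,d)$.
\begin{enumerate}
\item[(i)] If $d=3$ and $0<\ell<2$, then $C$ crosses $[0,\ell]\times[0,1]^2$
with positive probability.
\item[(ii)] For every $d\geq3$ there is a $y\in\R^d$ such that $C$ crosses
$y+[0,1]^d$ with positive probability.
\end{enumerate}
\end{theorem}

\noindent{\bf Remark.} When $N$ is even and $d\geq4$ we do not prove that one
can take $y=0$, so this paper does not settle the conjectures in that case.
We do show that they can fail only if a fixed affine subspace of dimension at
most $d/2$ already contains nontrivial connected subsets of $C$ at
$\hat p_c(N,d)$. \\

The grid causes no such trouble in models that are invariant under rotations.
In the \emph{scale invariant Boolean model}, one takes a Poisson process of
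points $(x,\rho)\in\R^d\times(0,1/4]$ with intensity
$\lambda\rho^{-d-1}dx\,d\rho$, and removes from $\R^d$ the open Euclidean ball
with center $x$ and radius $\rho$ for each point. (The value $1/4$ only fixes
the unit of length.) What remains is the \emph{vacant set}. Let $\lambda_c$ be
the supremum of the $\lambda$ for which it is not almost surely totally
disconnected. Broman and Camia~\cite{BC10} proved that $0<\lambda_c<\infty$,
that shells are crossed with positive probability at $\lambda_c$, and that
squares are too when $d=2$.

\begin{theorem}\label{thm-balls}
Let $d\geq2$ and $0<\lambda\leq\lambda_c$. For every box $R$, the vacant set
crosses $R$ with positive probability, and the probability that it crosses
$tR$ tends to one as $t\to\infty$. In particular, the crossing probability of
every box is discontinuous at $\lambda_c$.
\end{theorem}

All three theorems are deduced in Section~\ref{sec-applications} from the
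result of the next section.

\section{An RSW Theorem for Self-Similar Random Sets}\label{sec-general}

Distances are measured in the maximum norm $\|\cdot\|$, and $B(x,\epsilon)$ is
the open ball in this norm. A \emph{continuum} is a nonempty compact connected
set, and it is \emph{nontrivial} if it has more than one point. We use the
following standard facts (see~\cite{Nadler}). The continua in a compact set
form a compact space in the Hausdorff metric. A closed subset of $\R^d$ that
is not totally disconnected contains a nontrivial continuum. A continuum of
diameter at least $\delta$ contains, through each of its points, a continuum
of diameter $\delta$. A continuum that meets two parallel hyperplanes contains
one that meets both and lies between them.

Fix $N\geq2$. The \emph{cubes of level} $k\geq0$ are the sets
$Q=N^{-k}(z+[0,1]^d)$, $z\in\Z^d$. A \emph{configuration} $\omega$ gives each
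cube $Q$ of level at least one a \emph{mark} $\omega(Q)$ in a compact metric
space $E$. The space of configurations has the product topology, and under $\P$
the marks are independent with a common law $\mu$. For $Q$ as above we put
\[
S_Qx:=N^kx-z,\qquad (S_Q\omega)(Q'):=\omega(S_Q^{-1}Q').
\]
Thus $S_Q$ magnifies the picture around $Q$ and forgets the first $k$ levels.
These maps preserve $\P$, and a composition of two of them is again one of
them.

We consider a rule that assigns a set $C=C(\omega)\subset\R^d$ to each
configuration, subject to the following hypotheses.

\medskip
\noindent{\bf H1}: The set $\{(\omega,x):x\in C(\omega)\}$ is closed.

\noindent{\bf H2}: $S_QC(\omega)\subset C(S_Q\omega)$ for every $\omega$ and
every cube $Q$ of level $k\geq0$.

\noindent{\bf H3}: Whether $x\in C(\omega)$ depends only on the marks of the
cubes contained in $x+[-1,1]^d$.

\noindent{\bf H4}: $\P(x\in C)=0$ for every $x$.
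\medskip

\noindent We say that the model is \emph{connected} if $C$ contains a
nontrivial continuum with positive probability. In that case we let $r$ be the
least integer such that, with positive probability, $C$ contains a nontrivial
continuum lying in some affine subspace of dimension $r$.

\begin{theorem}\label{thm-general}
Assume {\bf H1}--{\bf H4}, and suppose that the model is connected. Then
$r\geq2$, and there is a deterministic affine subspace $L$ of dimension $r$
with the following property. For every continuum $K\subset L$ and every
$\epsilon>0$, the probability that $L\cap N^{-k}C$ contains a continuum at
Hausdorff distance less than $\epsilon$ from $K$ tends to one as $k\to\infty$.
\end{theorem}

It is convenient to restate the conclusion. Put
$C^{(k)}(\omega):=S_Q^{-1}C(S_Q\omega)$, where $Q$ is any cube of level $k$.
By {\bf H2}, this closed set does not depend on $Q$ and increases with $k$. It
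has the law of $N^{-k}C$, and should be thought of as the set obtained by
ignoring the first $k$ levels. A \emph{strand} of $\omega$ is a continuum
contained in some $C^{(k)}(\omega)$. The union of two intersecting strands is
a strand, and the following properties are immediate from the definitions.
\begin{itemize}
\item[(S1)] $S_Q$ maps the strands of $\omega$ bijectively onto those of
$S_Q\omega$. So the law of the family of strands is invariant under the maps
$x\mapsto N^kx+z$, with $k\in\Z$ and $z\in\Z[1/N]^d$.
\item[(S2)] For every $k$, the strands contained in an open set $U$ are
determined by the marks of the cubes of level greater than $k$ contained in
$U$.
\item[(S3)] Almost surely, no nontrivial strand lies in an affine subspace of
dimension $r-1$.
\end{itemize}
Theorem~\ref{thm-general} says that, almost surely, every continuum in $L$ is
a Hausdorff limit of strands contained in $L$. The existence of strands with
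the properties used below always defines a countable union of compact sets of
configurations, so there are no problems of measurability.

Here is an outline of the proof. We pick a random point $X$ on a continuum in
$C$ and magnify the picture around it. In Section~\ref{sec-zoom} this is made
into a stationary process, in such a way that the marks seen around $X$ have
finite entropy relative to $\P$. Now consider the collection of all routes
that strands can follow from $X$, with $X$ taken as the origin. By
Kolmogorov's zero-one law, this collection can be read off from an arbitrarily
small neighborhood of $X$. An entropy computation shows that nothing which can
be read off in this way depends on the choices made in picking $X$. So two
typical points $x$ and $y$ of the same continuum offer the same routes. But a
route from $y$ can be preceded by the passage from $x$ to $y$, and the result,
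being a route from $x$, is again a route from $y$. Repeating this, we can take
as many steps $y-x$ as we like.

\medskip
\noindent{\bf Remark.} The stationary process is modeled on Furstenberg's
CP-chains \cite{Furstenberg,HS}, and we use a theorem of Rokhlin and
Sinai~\cite{RS}, whose proof is recalled in Appendix~A. The idea of obtaining
translation invariance from the constancy of an object along a leaf is
familiar from measure rigidity (see, e.g.,~\cite{KS}).

\section{The Zoom Process}\label{sec-zoom}

In this section and the next, the model satisfies {\bf H1}--{\bf H3} and is
connected. Hypothesis {\bf H4} is used only at the end of
Section~\ref{sec-proof-general}.

We write $H$ for Shannon entropy and $I$ for mutual information. If $\eta$ is
a random family of marks with law $\nu$, then $D(\eta)=D(\nu)$ denotes the
relative entropy of $\nu$ with respect to the corresponding product of copies
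of $\mu$. If $Z$ takes finitely many values, $D(\eta\,|\,Z)$ is the mean
relative entropy of the law of $\eta$ given $Z$. We need some standard facts
(see, e.g.,~\cite{Gray}).
\begin{itemize}
\item[(E1)] $D$ is convex and weakly lower semicontinuous. If $D(\nu)<\infty$,
then $\nu$ is absolutely continuous, and every set of full $\nu$-measure has
product measure at least $e^{-D(\nu)}$.
\item[(E2)] The relative entropies of the marginals of $\nu$ on disjoint
families of cubes add up to at most $D(\nu)$.
\item[(E3)] $D(\eta\,|\,Z)=D(\eta)+I(\eta;Z)$. Hence
$D(\eta\,|\,Z,Z')\leq D(\eta\,|\,Z)+H(Z')$.
\item[(E4)] If $I(\zeta;Y\,|\,\eta)<\infty$, then the law of $\zeta$ given
$(Y,\eta)$ is almost surely absolutely continuous with respect to its law
given $\eta$.
\end{itemize}

\subsection{Construction}

Let $\mathcal K$ be the compact space of continua that have diameter one, meet
$[0,1]^d$, and lie in an affine subspace of dimension $r$. They are all
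contained in $[-1,2]^d$. Let $W:=[-2,3]^d$, and let $\mathcal W$ be the family
of cubes of level at least one contained in $W$. By {\bf H3}, the marks of
$\mathcal W$ determine which members of $\mathcal K$ lie in $C$.

The event $\Omega_0$ that some member of $\mathcal K$ lies in $C$ has positive
probability. Indeed, a nontrivial continuum in $C(\omega)$ that lies in an
$r$-dimensional affine subspace has a subcontinuum of diameter $N^{-k}$ for
some $k$. Then $S_Q\omega\in\Omega_0$ for a cube $Q$ of level $k$ meeting this
subcontinuum, and there are only countably many cubes.

Let $\mathcal E_\delta$ be the event that $C$ contains a member of
$\mathcal K$ lying within distance $\delta$ of an affine subspace of dimension
$r-1$. By compactness $\mathcal E_\delta$ decreases to $\mathcal E_0$ as
$\delta\downarrow0$, and $\P(\mathcal E_0)=0$ by the definition of $r$. We put
$\kappa:=2\cdot5^d(5d+1)+1$, and fix $M=N^m$ so large that
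\begin{equation}\label{eq-M}
M\geq2\cdot5^d\qquad\text{and}\qquad\P(\mathcal E_{2/M})<e^{-\kappa}.
\end{equation}

A \emph{cover} of $K\in\mathcal K$ is a set $A$ of cubes of level $m$, each
meeting $K$, whose union contains $K$. A \emph{zoom process} is a random
sequence $(\omega_n,K_n,A_n,Q_n)$, indexed by $n\geq0$ or by $n\in\Z$, with the
following properties.
\begin{itemize}
\item[(Z1)] $K_n\in\mathcal K$, $K_n\subset C(\omega_n)$, $A_n$ is a cover of
$K_n$, and $Q_n\in A_n$.
\item[(Z2)] $\omega_{n+1}=S_{Q_n}\omega_n$ and $K_{n+1}\subset S_{Q_n}K_n$.
\item[(Z3)] Let $\mathcal F_n$ be generated by $(\omega_j,K_j,A_j)_{j\leq n}$
and $(Q_j)_{j<n}$. Given $\mathcal F_n$, the cube $Q_n$ is uniformly
distributed on $A_n$.
\end{itemize}
The law of $\omega_n$ is not required to be $\P$. We write $\eta_n$ for the
restriction of $\omega_n$ to $\mathcal W$. Since $S_{Q_n}^{-1}W\subset W$, the
pair $(\eta_n,Q_n)$ determines $\eta_{n+1}$.

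The first lemma expresses the fact that a connected set cannot consist mostly
of places where the marks are very atypical.

\begin{lemma}\label{lemma-contraction}
For every zoom process and every $\mathcal F_n$-measurable $Z$ with finitely
many values,
\[
D(\eta_{n+1}\,|\,Z)\leq\tfrac12\kappa+\tfrac12D(\eta_n\,|\,Z).
\]
\end{lemma}

\noindent{\bf Proof.} Conditioning on the value of $Z$ preserves (Z3) at time
$n$, so we may take $Z$ constant. We may also assume that the law $\nu$ of
$\eta_n$ has finite relative entropy, and hence a density $f$. Let $\pi_A$ be
the probability that $A_n=A$. When $\pi_A>0$, let $\nu_A$ be the law of
$\eta_n$ given $A_n=A$, and let $\nu_{A,Q}$ be its marginal on
$S_Q^{-1}\mathcal W$, transported to $\mathcal W$ by $S_Q$. By (Z2) and (Z3),
$\eta_{n+1}$ has law $\sum_A\pi_A|A|^{-1}\sum_{Q\in A}\nu_{A,Q}$.

Sort the cubes $Q=M^{-1}(z+[0,1]^d)$ into $5^d$ classes according to $z$
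modulo $5$. Within a class the families $S_Q^{-1}\mathcal W$ are disjoint. By
(E1) and (E2),
\begin{equation}\label{eq-step1}
D(\eta_{n+1})\leq5^d\sum_A\frac{\pi_A}{|A|}D(\nu_A).
\end{equation}
Since $\pi_A\nu_A\leq\nu$, we have
$D(\nu_A)\leq\log(1/\pi_A)+\int\log^+f\,d\nu_A$. Moreover
$\int\log^+f\,d\nu\leq D(\nu)+1$, and $|A|\geq M$ because $A$ covers a
continuum of diameter one. Therefore
\begin{equation}\label{eq-step2}
\sum_A\frac{\pi_A}{|A|}D(\nu_A)\leq
\sum_A\frac{\pi_A\log(1/\pi_A)}{|A|}+\frac{D(\nu)+1}{M}.
\end{equation}

A cover is connected in the graph in which touching cubes are adjacent, and
this graph has degree less than $3^d$. Walking around a spanning tree, we see
that the number of covers with $s\geq M$ cubes is at most
$(3M+2)^d3^{2ds}\leq45^{ds}\leq e^{4ds}$. The inequality
$\pi\log(1/\pi)\leq\pi t+e^{-t}$, with $t=5d|A|$, now bounds the sum on the
right of~(\ref{eq-step2}) by $5d+\sum_{s\geq1}e^{-ds}\leq5d+1$. Together
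with~(\ref{eq-M}) and~(\ref{eq-step1}), this gives the lemma. {QED}

\begin{lemma}\label{lemma-stationary}
There is a stationary ergodic zoom process, indexed by $\Z$, with
$D(\eta_0)\leq\kappa$.
\end{lemma}

\noindent{\bf Proof.} The sequences that satisfy (Z1) and (Z2) form a compact
space. Condition (Z3) says that $g1_{\{Q_n=Q\}}$ and
$g1_{\{Q\in A_n\}}/|A_n|$ have the same expectation, for every cube $Q$ and
every continuous function $g$ of finitely many of the variables generating
$\mathcal F_n$. As $A_n$ and $Q_n$ range over finite sets, it follows that the
laws of zoom processes form a compact convex set, which the shift maps into
itself.

We first construct a process indexed by $n\geq0$. Let $\omega_0$ have law
$\P(\,\cdot\,|\,\Omega_0)$, and choose $K_0\in\mathcal K$ inside $C(\omega_0)$.
Given $K_n$, let $A_n$ consist of all cubes of level $m$ that meet it, and
choose $Q_n$ uniformly in $A_n$. The continuum $S_{Q_n}K_n$ has diameter $M$
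and meets $[0,1]^d$, so it contains some $K_{n+1}\in\mathcal K$. By {\bf H2},
$K_{n+1}$ lies in $C(S_{Q_n}\omega_n)$. The continua can be chosen measurably,
since a closed relation between compact metric spaces has a Borel selection.

We have $D(\eta_0)<\infty$, so $\limsup_nD(\eta_n)\leq\kappa$ by
Lemma~\ref{lemma-contraction}. Average the laws of the first $n$ shifts of the
process, take a subsequential weak limit, and extend the resulting stationary
process to $\Z$. By (E1) it satisfies $D(\eta_0)\leq\kappa$.

The laws of stationary zoom processes with $D(\eta_0)\leq\kappa$ thus form a
nonempty compact convex set. Take an extreme point, and suppose that it has an
invariant event of probability strictly between zero and one. Up to a null
set, this event belongs to every $\mathcal F_n$. So conditioning on it, or on
its complement, gives a stationary zoom process. The conditioned laws have
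bounded densities with respect to the original one, so $D(\eta_0)$ is finite
for both. By stationarity and Lemma~\ref{lemma-contraction} it is then at most
$\kappa$, which contradicts extremality. {QED} \\

As a by-product we recover, in the present setting, the result of~\cite{BC10}
that the critical point belongs to the connected phase.

\begin{corollary}\label{cor-closed}
For a fixed rule $\omega\mapsto C(\omega)$ satisfying {\bf H1}--{\bf H3}, the
set of laws $\mu$ for which the model is connected is weakly closed.
\end{corollary}

\noindent{\bf Proof.} The event that $C$ contains a continuum of diameter one
meeting $[0,1]^d$ is closed, so its probability is upper semicontinuous in
$\mu$. By Lemma~\ref{lemma-stationary} and (E1), this probability is at least
$e^{-\kappa}$ whenever the model is connected, and $\kappa$ depends only on
$d$. {QED}

\subsection{Properties}

From now on we work with the process of Lemma~\ref{lemma-stationary}. We
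denote its law by $\P^*$, and identify events that differ by a $\P^*$-null
set. For $n\geq0$ let $T_n:=S_{Q_{n-1}}\cdots S_{Q_0}$, with $T_0$ the
identity. The continua $T_n^{-1}K_n$ are contained in $C(\omega_0)$, decrease
with $n$, and have diameter $M^{-n}$. They shrink to the point
\[
X_0=\lim_{n\to\infty}T_n^{-1}(0)\in K_0,
\]
which is a function of $Q_0,Q_1,\dots$. The corresponding point at time $n$ is
$X_n=T_nX_0\in K_n$.

Since $\eta_n$ has an absolutely continuous law and $\P(\mathcal E_0)=0$, the
affine hull of $K_n$ almost surely has dimension exactly $r$. By (Z2) these
hulls are parallel to one another. By ergodicity there is a deterministic
$r$-dimensional linear subspace $V$ such that $K_n\subset X_n+V$ almost
surely.

\begin{lemma}\label{lemma-spread}
Almost surely there are infinitely many $n\geq0$ for which the law of $X_0$
given $\mathcal F_n$ is not carried by an affine subspace of dimension $r-1$.
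\end{lemma}

\noindent{\bf Proof.} If this law is carried by such a subspace, then so is the
law of $X_n=T_nX_0$ given $\mathcal F_n$. Each $Q\in A_n$ has positive
conditional probability of being $Q_n$, and in that case
$X_n\in S_Q^{-1}[-1,2]^d$ is within distance $2/M$ of every point of $Q$. Since
$A_n$ covers $K_n$, it follows that $\omega_n\in\mathcal E_{2/M}$. But
$\P^*(\omega_0\in\mathcal E_{2/M})<1$ by~(\ref{eq-M}) and (E1). The ergodic
theorem completes the proof. {QED} \\

We write $Q_i^j$ for $(Q_i,\dots,Q_j)$, and similarly for other sequences. The
\emph{local picture} at time $n$ is
\[
Y_n:=(\eta_n,Q_n,Q_{n+1},\dots).
\]
It determines $X_n$ and $Y_{n+1}$. The next lemma says that the exact position
of the point carries little information about larger scales.

\begin{lemma}\label{lemma-information}
The quantity $J_n:=I\big((\eta_0,Q_0^{n-1});Y_n\,|\,\eta_n\big)$ is finite, and
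$J_n/n\to0$.
\end{lemma}

\noindent{\bf Proof.} Let $a(n):=H(Q_0^{n-1}\,|\,\eta_0)<\infty$. Since $\eta_n$
is a function of $(\eta_0,Q_0^{n-1})$, stationarity and the chain rule give
\begin{align*}
I\big((\eta_0,Q_0^{n-1});Q_n^{n+j-1}\,|\,\eta_n\big)
&=H(Q_n^{n+j-1}\,|\,\eta_n)-H(Q_n^{n+j-1}\,|\,\eta_0,Q_0^{n-1})\\
&=a(n)-\big(a(n+j)-a(j)\big).
\end{align*}
The left side is nonnegative, so $a$ is subadditive and $a(n)/n$ has a finite
limit $h$. As $j\to\infty$ the left side increases to $J_n$, while the
Ces\`aro means in $j$ of $a(n+j)-a(j)$ tend to $nh$. Hence $J_n=a(n)-nh$.
{QED}

\begin{lemma}\label{lemma-ac}
Let $U\subset\R^d$ be bounded, and let $\zeta_n$ be the restriction of
$\omega_n$ to the cubes that are contained in $U$ but not in $W$. Almost
surely, the law of $\zeta_n$ given $Y_n$ is absolutely continuous with respect
to the product measure.
\end{lemma}

\noindent{\bf Proof.} By stationarity we may take $n$ large. We have
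$W\supset X_0+[-1,1]^d$, so $T_nW$ contains $X_n+[-M^n,M^n]^d$, and therefore
$U\cup W$. Thus $(\eta_n,\zeta_n)$ is obtained from $\eta_0$ by selecting and
relabeling coordinates, in one of finitely many ways, which is specified by
$Q_0^{n-1}$. It follows that the law of $(\eta_n,\zeta_n)$ is absolutely
continuous with respect to the product measure, and so, almost surely, is the
law of $\zeta_n$ given $\eta_n$. It also follows that
$I(\zeta_n;Y_n\,|\,\eta_n)\leq J_n<\infty$. Now apply (E4). {QED} \\

Let $\mathcal T:=\bigcap_n\sigma(Y_n)$. This $\sigma$-algebra is invariant
under the shift, and describes what can be seen in arbitrarily small
neighborhoods of the point. We show that all of it is known before the point
is chosen.

\begin{lemma}\label{lemma-tail}
$\mathcal T\subset\mathcal F_0$.
\end{lemma}

\noindent{\bf Proof.} Let $\tau_0$ be the indicator of an event in
$\mathcal T$, and let $\tau_j$, $j\in\Z$, be its shifts. By the theorem of
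Rokhlin and Sinai stated in Appendix~A, applied to
$\xi_n=(Q_{n-1},\omega_n,K_n,A_n)$, it suffices to prove that
$H(\tau_0^{n})=o(n)$.

Fix $\epsilon\in(0,1/2)$. Since $\tau_0$ is a function of $Y_0$, there are an
$\ell\geq1$ and a $\{0,1\}$-valued function $f_0$ of $(\eta_0,Q_0^{\ell-1})$
with $\P^*(f_0\neq\tau_0)\leq\epsilon$. Let $f_j$ be its shifts, and put
$Z_n:=f_0^{n-\ell}$, taking $Z_n$ constant for $n<\ell$. Then $Z_n$ is a
function of $(\eta_0,Q_0^{n-1})$, and in particular is
$\mathcal F_n$-measurable. By (E3) and Lemma~\ref{lemma-contraction},
\[
D(\eta_{n+1}\,|\,Z_{n+1})\leq\log2+D(\eta_{n+1}\,|\,Z_n)
\leq\log2+\tfrac12\kappa+\tfrac12D(\eta_n\,|\,Z_n).
\]
By induction, $I(Z_n;\eta_n)\leq D(\eta_n\,|\,Z_n)\leq\kappa+2\log2$ for all
$n\geq0$. Hence, by Lemma~\ref{lemma-information},
\[
I(Z_n;Y_n)=I(Z_n;\eta_n)+I(Z_n;Y_n\,|\,\eta_n)\leq\kappa+2\log2+J_n=o(n).
\]
Every $\tau_j$ is $\mathcal T$-measurable, and so is a function of $Y_n$.
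Therefore
\[
H(\tau_0^{n-\ell})\leq I(Z_n;Y_n)+H(\tau_0^{n-\ell}\,|\,Z_n)
\leq o(n)+nH(\tau_0\,|\,f_0).
\]
Finally,
$H(\tau_0\,|\,f_0)\leq-\epsilon\log\epsilon-(1-\epsilon)\log(1-\epsilon)$, and
$\epsilon$ was arbitrary. {QED}

\section{Proof of Theorem~\ref{thm-general}}\label{sec-proof-general}

A \emph{route} is a list $\bu=(\epsilon;u_1,\dots,u_s)$ with $\epsilon>0$,
$s\geq1$ and $u_i\in V$. For $t>0$ we write
$t\bu:=(t\epsilon;tu_1,\dots,tu_s)$. A \emph{$\bu$-chain at $x$} is a sequence
of strands $\Gamma_1,\dots,\Gamma_s$ such that consecutive strands intersect
and
\[
\Gamma_i\subset(x+V)\cap B(x+u_i,\epsilon)\qquad\text{for all }i.
\]
The chain is \emph{rooted} if $x\in\Gamma_1$. Let $\Sigma(\omega,x)$ be the set
of routes $\bu$ for which $\omega$ has a rooted $\bu$-chain at $x$.

Fix a countable dense subset of $V$, and call a route \emph{rational} if
$\epsilon$ is rational and all $u_i$ belong to this subset. Since strands are
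compact and the balls are open, $\bu\in\Sigma(\omega,x)$ if and only if there
is a rational $\bu'\in\Sigma(\omega,x)$ of the same length with
$\|u_i'-u_i\|+\epsilon'\leq\epsilon$ for all $i$. So $\Sigma(\omega,x)$ is
determined by its rational members, and we regard it as a countable family of
Borel indicator functions of $(\omega,x)$.

\begin{lemma}\label{lemma-routes}
The set $\Sigma:=\Sigma(\omega_0,X_0)$ is $\mathcal F_0$-measurable.
\end{lemma}

\noindent{\bf Proof.} Let $\bu$ be any route. By (S2), the event
$\{\bu\in\Sigma(\omega_n,X_n)\}$ is determined by $X_n$, $\eta_n$ and the
marks $\zeta_n$ of Lemma~\ref{lemma-ac}, for a suitable bounded $U$. Fix the
values of $X_n$ and $\eta_n$. Again by (S2), the event is then unaffected by
changes in finitely many coordinates of $\zeta_n$. By Kolmogorov's zero-one
law, it has probability zero or one under the product measure for $\zeta_n$.
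By Lemma~\ref{lemma-ac}, its $\P^*$-probability given $Y_n$ is also zero or
one. So it belongs to $\sigma(Y_n)$.

By (S1), $\{\bu\in\Sigma\}=\{M^n\bu\in\Sigma(\omega_n,X_n)\}$ for every
$n\geq0$. Hence $\{\bu\in\Sigma\}\in\mathcal T$, and Lemma~\ref{lemma-tail}
applies. {QED}

\begin{lemma}\label{lemma-all}
Almost surely, $\Sigma$ contains every route $(\epsilon;u_1,\dots,u_s)$ such
that $\|u_i-u_{i-1}\|<\epsilon$ for $1\leq i\leq s$, where $u_0:=0$.
\end{lemma}

\noindent{\bf Proof.} For $n\geq0$, the configuration $\omega_0$, its strand
$T_n^{-1}K_n$ and, by Lemma~\ref{lemma-routes}, the set $\Sigma$ are all
$\mathcal F_n$-measurable. So the law of $X_0$ given $\mathcal F_n$ is almost
surely carried by
\[
\{x\in T_n^{-1}K_n:\Sigma(\omega_0,x)=\Sigma\}.
\]
By Lemma~\ref{lemma-spread}, for infinitely many $n$ this set contains
affinely independent points $x_0,\dots,x_r$. Consider such an $n$, and put
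$\delta:=2M^{-n}$.

Clearly $(\delta;0)\in\Sigma$. Moreover, for $v=x_j-x_i$,
\begin{equation}\label{eq-prefix}
(\delta;w_1,\dots,w_t)\in\Sigma\quad\Longrightarrow\quad
(\delta;0,v+w_1,\dots,v+w_t)\in\Sigma.
\end{equation}
Indeed, since $\Sigma=\Sigma(\omega_0,x_j)$, the first route has a rooted chain
at $x_j$. Put the strand $T_n^{-1}K_n$ in front of it. This strand contains
$x_i$ and $x_j$ and lies in $(x_i+V)\cap B(x_i,\delta)$, so we obtain a rooted
chain at $x_i$ for the second route. Since $\Sigma(\omega_0,x_i)=\Sigma$, this
proves~(\ref{eq-prefix}).

The vectors $x_i-x_0$, $1\leq i\leq r$, form a basis of $V$. They generate a
lattice whose cells have diameter at most $rM^{-n}$. By~(\ref{eq-prefix}) and
induction, $(\delta;w_1,\dots,w_t)\in\Sigma$ for every nearest-neighbor walk
$w_1=0,w_2,\dots,w_t$ on this lattice.

Now take a route as in the statement. Following the cells met by the polygonal
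path $u_0,u_1,\dots,u_s$, we find such a walk made of $s$ consecutive portions,
the $i$-th of which stays within distance $rM^{-n}$ of the segment
$[u_{i-1},u_i]$. Take a rooted chain at $X_0$ for this walk, and let $\Gamma_i$
be the union of the strands belonging to the $i$-th portion. The segment is a
compact subset of $B(u_i,\epsilon)$, so $\Gamma_i\subset B(X_0+u_i,\epsilon)$
if $n$ is large. Then $\Gamma_1,\dots,\Gamma_s$ is the required chain.
{QED} \\

It remains to return from $\P^*$ to $\P$. \\

\noindent{\bf Proof of Theorem~\ref{thm-general}.} Call a rational route
\emph{remote} if $\|u_i-u_{i-1}\|<\epsilon$ for $2\leq i\leq s$ and
$\|u_i\|>2\epsilon$ for all $i$. Let $G(x,\bu)$ be the set of configurations
that have a $\bu$-chain at $x$, rooted or not.

Fix a remote route $\bu$. It is the final part of a route of the kind
considered in Lemma~\ref{lemma-all}, so $\omega_0\in G(X_0,\bu)$ almost surely.
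Equivalently, $\omega_n\in G(X_n,M^n\bu)$. Choose $n$ with $M^n\epsilon>5$. The
balls $B(X_n+M^nu_i,M^n\epsilon)$ are then disjoint from $W$. Given $Y_n$, the
event $\{\omega_n\in G(X_n,M^n\bu)\}$ therefore depends only on $\zeta_n$, for
a suitable bounded $U$, and it has conditional probability one. By
Lemma~\ref{lemma-ac}, $\P(G(x,M^n\bu))>0$ for almost every value $x$ of $X_n$.
Each of the finitely many possible maps $T_n$ preserves $\P$, so by (S1),
$\P(G(x,\bu))>0$ for almost every value $x$ of $X_0$. By (S2) and the zero-one
law, this probability is one.

There are countably many remote routes. We can therefore fix a point $x$ such
that $\P(G(x,\bu))=1$ for all of them, and we put $L:=x+V$. The union of a
$\bu$-chain at $x$ is a strand in $L$ within Hausdorff distance $\epsilon$ of
$\{x+u_1,\dots,x+u_s\}$. Hence, $\P$-almost surely, every polygonal path in
$L\setminus\{x\}$ is a Hausdorff limit of strands in $L$.

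If $L$ were a line, a nontrivial strand in $L$ would be a segment, and would
meet a fixed countable dense subset of $L$. By {\bf H4} this has probability
zero. So $r\geq2$. Every continuum in $L$ is then a Hausdorff limit of
polygonal paths in $L\setminus\{x\}$, and the theorem follows. {QED}

\section{Proofs of Theorems~\ref{thm-cube}, \ref{thm-boxes}
and~\ref{thm-balls}}\label{sec-applications}

\subsection{Proofs of Theorems~\ref{thm-cube} and~\ref{thm-boxes}}

Take $E=\{0,1\}$ and $\mu(\{1\})=p$. Let $C(\omega)$ be the set of points that
lie in a nested sequence of cubes of levels $1,2,\dots$, all with mark $1$.
This is the set $C$ of the introduction. It contains $C_N$ and agrees with it
on $(0,1)^d$. The set $C^{(k)}$ is described in the same way, with sequences
starting at level $k+1$. Hypotheses {\bf H1}--{\bf H3} are clear, and {\bf H4}
holds for $p<1$ because $\P(x\in C)\leq2^dp^k$ for all $k$.

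We fix $p=\hat p_c(N,d)$. By Corollary~\ref{cor-closed} the model is connected,
so Theorem~\ref{thm-general} provides a subspace $L$, with direction $V$. The
model is invariant under permutations and sign changes of the coordinates, so
we are free to apply these to $L$.

To pass from strands to subsets of $C$ we condition on complete retention of
the first levels, as in~\cite{ChCh,BC08}. Let $w_i(\Gamma)$ denote the length
of the projection of a continuum $\Gamma$ on the $i$-th axis.

\begin{lemma}\label{lemma-transfer}
(a) If with positive probability some strand crosses a given box, then with
positive probability $C$ crosses it.

(b) Let $\ell>0$ and $j\in\Z$. Suppose that with positive probability there is
a strand $\Gamma$ with $w_1(\Gamma)>\ell N^j$ and $w_i(\Gamma)<N^j$ for all
$i\geq2$. Then $C$ crosses $[0,\ell]\times[0,1]^{d-1}$ with positive
probability. If $\ell=1$, then $\theta_{N,d}(p)>0$.
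\end{lemma}

\noindent{\bf Proof.} (a) For some $k$, the set $C^{(k)}$ crosses the box with
positive probability. The event that all cubes of levels $1,\dots,k$ meeting
the box have mark $1$ is independent of $C^{(k)}$ and has positive
probability. On this event $C$ and $C^{(k)}$ agree in the box.

(b) One of the countably many maps $x\mapsto N^{-j}x+z$, $z\in\Z[1/N]^d$,
sends $\Gamma$ to a continuum in $\R\times(0,1)^{d-1}$ whose first projection
contains $[0,\ell]$. By (S1), with positive probability there is a strand of
this kind, and hence a strand in $[0,\ell]\times(0,1)^{d-1}$ that meets both
ends. As in (a), with positive probability $C$ contains such a continuum. If
$\ell=1$, then for each small $\delta>0$ it has a subcontinuum in
$[\delta,1-\delta]\times(0,1)^{d-1}$ meeting both ends. These subcontinua lie in
the compact set $C_N$, and a subsequential limit as $\delta\to0$ crosses
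$[0,1]^d$. {QED} \\

We will use a generic direction in $V$. Choose a nonzero $v\in V$ that lies in
none of the hyperplanes $x_i=\pm x_j$, $i\neq j$, except those that contain
$V$. After rescaling $v$ and applying a symmetry, we may assume that
\begin{equation}\label{eq-v}
v_1=\dots=v_q=1\qquad\text{and}\qquad|v_i|<1\quad\text{for }i>q,
\end{equation}
for some $q\geq1$. By the choice of $v$, there are constants $c_j$ such that
\begin{equation}\label{eq-tie}
x_j=x_1+c_j\qquad\text{for all }x\in L\text{ and }j\leq q.
\end{equation}

\medskip
\noindent{\bf Proof of Theorem~\ref{thm-boxes}.} (i) Here $d=3$, so $V$
contains a plane $a_1x_1+a_2x_2+a_3x_3=0$. For this part we use the symmetries
to arrange that $0\leq a_1\leq a_2\leq a_3$. Then $V$ contains $(1,-t,-t)$,
where $t=a_1/(a_2+a_3)\leq1/2$. A segment in $L$ in this direction with
$\ell<w_1<2$ has $w_2,w_3<1$. Almost surely there is a strand satisfying the
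same strict inequalities, and Lemma~\ref{lemma-transfer}(b) applies.

(ii) Fix $x\in L$ and take $v$ as in~(\ref{eq-v}). Put $y_i:=x_i$ for
$i\leq q$, and $y_i:=x_i+(v_i-1)/2$ for $i>q$. For small $\delta>0$, on the
segment $\{x+tv:-\delta\leq t\leq1+\delta\}$ each coordinate with index $i>q$
stays in $(y_i,y_i+1)$. The same holds for a strand in $L$ close enough to this
segment. That strand has a subcontinuum whose first projection is
$[y_1,y_1+1]$, and by~(\ref{eq-tie}) this subcontinuum lies in $y+[0,1]^d$. Now
use Lemma~\ref{lemma-transfer}(a). {QED} \\

\noindent{\bf Proof of Theorem~\ref{thm-cube}.} For $d=3$, take $\ell=1$ in the
proof of Theorem~\ref{thm-boxes}(i) and use the last assertion of
Lemma~\ref{lemma-transfer}(b).

Now let $N$ be odd and $d$ arbitrary, and take $v$ as in~(\ref{eq-v}). Fix
$\ell>N$ such that $\ell|v_i|<N$ for all $i>q$. Almost surely there is a strand
$\Gamma\subset L$, close to a segment with increment $\ell v$, such that
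\begin{equation}\label{eq-widths}
w_1(\Gamma)>N\qquad\text{and}\qquad w_i(\Gamma)<N\quad\text{for }i>q.
\end{equation}
We will reduce the widths $w_2,\dots,w_q$ by folding $L$, without changing the
law of the marks along it.

Let $\psi:\R\to[-1/2,1/2]$ be the continuous zigzag function given by
$\psi(t)=t$ for $|t|\leq1/2$ and $\psi(t+1)=-\psi(t)$. Consider the intervals
$[iN^{-k},(i+1)N^{-k}]$, $i\in\Z$, of level $k$. The function $\psi$ is
$1$-Lipschitz and sends midpoints of such intervals to midpoints. So it maps
each such interval $\Delta$ into the interval $\psi^*(\Delta)$ of level $k$
centered at the image of its midpoint. As $\psi$ is not constant on any
interval, $\psi^*$ preserves inclusions between intervals of different levels.
Because $N$ is odd, the turning points of $\psi$, which form the set
$\Z+1/2$, are midpoints at every level. So $\psi$ is an isometry between
consecutive midpoints, and
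\begin{equation}\label{eq-adjacent}
\psi^*(\Delta)\neq\psi^*(\Delta')\quad\text{for adjacent intervals $\Delta$ and
$\Delta'$ of the same level.}
\end{equation}

Define
\[
\Phi(x):=(x_1,\psi(x_2),\dots,\psi(x_q),x_{q+1},\dots,x_d),
\]
and let $\Phi^*$ act on cubes by applying $\psi^*$ to the factors $2,\dots,q$.
Then $\Phi(Q)\subset\Phi^*(Q)$, and $\Phi^*$ preserves levels and inclusions.
Let $L':=\{x\in L:x_1\notin\Z[1/N]\}$. We claim that $\Phi^*$ is injective on
the cubes that meet $L'$. If $Q=\Delta_1\times\dots\times\Delta_d$ is such a
cube, then $\Phi^*(Q)$ determines $\Delta_1$ and
$\Delta_{q+1},\dots,\Delta_d$. For $2\leq j\leq q$, equation~(\ref{eq-tie})
shows that $\Delta_j$ meets the interior of $\Delta_1+c_j$. This leaves one
possibility for $\Delta_j$, or two adjacent ones, and~(\ref{eq-adjacent})
distinguishes between the two. This proves the claim.

We may therefore define a configuration $\omega'$ by setting
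$\omega'(\Phi^*(Q)):=\omega(Q)$ for every cube $Q$ that meets $L'$, and giving
all other cubes new independent marks. It has law $\P$. If
$x\in L'\cap C^{(k)}(\omega)$, then $\Phi^*$ turns a nested sequence of cubes
with mark $1$ containing $x$ into one for $\omega'$ containing $\Phi(x)$. So
\begin{equation}\label{eq-image}
\Phi\big(L'\cap C^{(k)}(\omega)\big)\subset C^{(k)}(\omega').
\end{equation}

Almost surely, every set $\Gamma\cap\{x_1=t\}$ is nowhere dense in $\Gamma$.
Otherwise it would contain a nontrivial continuum, contrary to (S3), because
$L\cap\{x_1=t\}$ has dimension $r-1$. By Baire's theorem, $\Gamma\cap L'$ is
dense in $\Gamma$. Since $C^{(k)}(\omega')$ is closed, (\ref{eq-image}) shows
that $\Phi(\Gamma)$ is a strand of $\omega'$. It satisfies~(\ref{eq-widths}),
and its widths $w_2,\dots,w_q$ are at most $1$.
Lemma~\ref{lemma-transfer}(b), with $j=1$, gives $\theta_{N,d}(p)>0$.
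{QED} \\

\noindent{\bf Remark.} For even $N$ the turning points of $\psi$ are endpoints
of intervals, and~(\ref{eq-adjacent}) fails. If $q=1$, however, no folding is
needed. So if $\theta_{N,d}(\hat p_c)=0$, then $q\geq2$ for every generic $v$.
Call the $i$-th coordinate \emph{repeated} if $x_i=\pm x_j$ identically on $V$
for some $j\neq i$. Then $\|v\|$ is attained at a repeated coordinate for
generic $v\in V$, and by continuity for all $v\in V$. Up to sign, the repeated
coordinates give at most $d/2$ linear functionals on $V$, so $\dim L\leq d/2$.
This is the statement made after Theorem~\ref{thm-boxes}.

\subsection{Proof of Theorem~\ref{thm-balls}}

Take $N=2$ and $\Lambda:=[-1/2,3/2]^d$, and let $E$ be the space of nonempty
compact subsets of $\Lambda$. For a cube $Q$ of level $k\geq1$, let $O_Q$ be
the union of the balls with center in $Q$ and radius in
$(2^{-k-2},2^{-k-1}]$, and put $\omega(Q):=\Lambda\setminus S_QO_Q$. These
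marks are independent and identically distributed, and their law depends
continuously on $\lambda$. For an arbitrary configuration, declare
$x\in C(\omega)$ if $S_Qx\in\omega(Q)$ for every $Q$ such that $S_Qx$ is in the
interior of $\Lambda$. This rule satisfies {\bf H1}--{\bf H3}, and it produces
the vacant set. Hypothesis {\bf H4} holds because a given point is covered at
each level independently, with the same positive probability.

By monotonicity and Corollary~\ref{cor-closed}, the model is connected for all
$\lambda\leq\lambda_c$, so Theorem~\ref{thm-general} applies. The set $C^{(k)}$
is the complement of the balls of radius at most $2^{-k-2}$, and its law is
invariant under all Euclidean isometries. We may therefore assume that $L$
contains the line through the center of $R$ parallel to the first axis. Take a
segment of this line that extends beyond both ends of $R$. A strand close
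enough to it crosses $R$, so
\begin{equation}\label{eq-balls}
\lim_{k\to\infty}\P(C^{(k)}\text{ crosses }R)=1.
\end{equation}
Independently of $C^{(k)}$, there is a positive probability that no ball of
radius greater than $2^{-k-2}$ meets $R$. Hence $C$ crosses $R$ with positive
probability. Finally, for $t\geq2^k$ the set $t^{-1}C$ has the law of the
complement of the balls of radius at most $1/(4t)$, which contains $C^{(k)}$.
So~(\ref{eq-balls}) shows that the probability of crossing $tR$ tends to one.
{QED}

\appendix
\refstepcounter{section}
\section*{Appendix A}

The following is a form of a theorem of Rokhlin and Sinai~\cite{RS} (see also
Section~12 of~\cite{Rokhlin}): the Pinsker $\sigma$-algebra of a process is
contained in its past. We include the classical argument because the state
space in our application is infinite.

\begin{theorem}[\cite{RS}]
Let $(\xi_n)_{n\in\Z}$ be a stationary process with values in a compact metric
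space, and let $\mathcal F_n:=\sigma(\xi_j:j\leq n)$. Let $\tau_0$ be a
$\{0,1\}$-valued measurable function of the process, with shifts $\tau_j$. If
$H(\tau_1^n)=o(n)$, then $\tau_0$ is $\mathcal F_0$-measurable up to a null
set.
\end{theorem}

\noindent{\bf Proof.} Let $b$ be a Borel function with finitely many values,
and put $\beta_j:=b(\xi_j)$. By the chain rule,
\[
H(\beta_1^n)\leq H(\tau_1^n)+\sum_{j=1}^nH(\beta_j\,|\,\beta_1^{j-1},\tau_j).
\]
Dividing by $n$ and letting $n\to\infty$, we obtain
\[
H(\beta_0\,|\,\beta_{-\infty}^{-1})\leq
H(\beta_0\,|\,\beta_{-\infty}^{-1},\tau_0).
\]
So $\tau_0$ and $\beta_0$ are conditionally independent given
$\beta_{-\infty}^{-1}$, and
${\mathbb E}(\tau_0\,|\,\beta_{-\infty}^{0})=
{\mathbb E}(\tau_0\,|\,\beta_{-\infty}^{-1})$. Let $b$ run through a refining
sequence of finite partitions that generates the Borel sets. Martingale
convergence gives
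${\mathbb E}(\tau_0\,|\,\mathcal F_0)={\mathbb E}(\tau_0\,|\,\mathcal F_{-1})$.
The same argument applies to every shift of $\tau_0$, so
${\mathbb E}(\tau_0\,|\,\mathcal F_n)$ does not depend on $n$. Letting
$n\to\infty$, we find that it equals $\tau_0$. {QED}

\end{document}
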